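\documentclass[11pt]{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\NN}{\mathcal N}

\begin{document}

\title[Levi-flat hypersurfaces in the projective plane]{Levi-flat hypersurfaces and almost complex Stein structures in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q60, 32V40, 32U10, 53D35}

\begin{abstract}
We prove that $\CP^2$ contains smooth closed hypersurfaces which are Levi-flat for smooth almost complex structures arbitrarily $C^0$-close to the standard one. The structure can be chosen compatible with the Fubini--Study form. Alternatively, it can be chosen integrable near the hypersurface and such that both sides admit bounded strictly plurisubharmonic exhaustion functions. By the same method we split every closed symplectic four-manifold with rational symplectic class into two almost complex Stein domains with a common Levi-flat boundary.
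\end{abstract}

\maketitle

\section{Introduction}

By a theorem of K.~Diederich and J.E.~Forn\ae ss \cite{DF}, a smoothly bounded pseudoconvex domain in $\C^n$ has a strictly plurisubharmonic exhaustion function of the form $-|r|^\eta$, where $r$ is a defining function. K.~Diederich and A.~Sukhov \cite{DS} extended this to Levi convex domains in almost complex manifolds, assuming that there is a strictly plurisubharmonic function near the boundary. The basic obstruction to this assumption is a closed Levi-flat boundary. Whether such a boundary can occur in $\CP^n$ is a well-known problem, which arose in the study of minimal sets of holomorphic foliations \cite{CLS}. For $n\ge3$ it cannot, by the theorems of A.~Lins Neto \cite{LN} in the real analytic case and Y.-T.~Siu \cite{Si} in the smooth case. The same answer has long been conjectured for $n=2$; see the survey \cite{Sh}. The two sides of a Levi-flat hypersurface in $\CP^2$ would be Stein \cite{Ta} and would have exhaustion functions of the above form \cite{OS}.

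Since the work of M.~Gromov \cite{Gr} it is known that much of the geometry of $\CP^2$ persists for all almost complex structures tamed by the Fubini--Study form. It is therefore natural to ask whether Levi-flat hypersurfaces are excluded for symplectic reasons. The closest earlier result is due to B.~Deroin \cite{De}. For a Lipschitz structure close to the standard one he constructed a compact minimal lamination of $\CP^2$ with totally disconnected transversals. The aim of the present paper is to construct smooth hypersurfaces, for smooth structures.

We prove that \emph{every neighborhood of a line in $\CP^2$ contains a smooth closed hypersurface which is Levi-flat for a smooth almost complex structure compatible with the Fubini--Study form and arbitrarily $C^0$-close to the standard one}. Thus the almost complex form of the conjecture is false. For a second structure, also as close as we like to the standard one and integrable near the hypersurface, \emph{the same hypersurface is real analytic and Levi-flat, and both of its sides are Stein domains with strictly plurisubharmonic exhaustion functions $-|r|^\eta$} (Theorem \ref{plane}). We make no claim about the standard structure itself, or about closeness in stronger norms.\smallskip\\
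As a further application we show that \emph{every closed symplectic four-manifold with rational symplectic class splits, for a suitable tame structure, into two Stein domains with a common Levi-flat boundary} (Theorem \ref{sympl}). Here, as in \cite{DS}, a domain is called Stein if it has a strictly plurisubharmonic exhaustion function.

A thin tube around a smooth curve $\Gamma$ of genus $g\ge 1$ has a foliation transverse to its meridians exactly when the Milnor--Wood inequality $|\Gamma^2|\le 2g-2$ holds \cite{Wo}. For a plane curve of degree $d$ this inequality fails by $3d$. We use instead a curve with a singular point $x(y^2-x^{2k})=0$. At this point the tubes around the two tangent branches merge into one tube, which leaves along the third branch. This lowers the relevant Euler number by $k-5$, and there are plane curves for which $k$ is well above $3d$. The use of an almost holomorphic branched surface comes from \cite{De}, and the merging piece is a holomorphic version of the building block of Hirsch's foliation \cite{Hi}.

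Sections 2 and 3 contain preliminary material on the Levi form and on Levi-flat circle bundles. The hypersurface is constructed in Section 4 and the exhaustion functions in Section 5. Sections 6 and 7 treat the projective plane and general symplectic manifolds.

\section{Levi form and Levi-flat hypersurfaces}

All objects are of class $C^\infty$, and $(X,J)$ is an almost complex manifold of real dimension four with a Hermitian metric. For a real function $u$ and a tangent vector $v$ put
$$d^cu=-du\circ J,\qquad L_u(v)=dd^cu(v,Jv),\qquad |\partial u|^2(v)=du(v)^2+du(Jv)^2 .$$
The Hermitian form $L_u$ is the Levi form of \cite{DS}, and $u$ is strictly plurisubharmonic if $L_u>0$. We have
\begin{equation}\label{chain}
L_{\chi(u)}=\chi'(u)L_u+\chi''(u)|\partial u|^2 .
\end{equation}

Let $M=\{r=0\}$, with $dr\neq0$ on $M$, and let $H=TM\cap JTM$. The hypersurface $M$ is \emph{Levi-flat} if $L_r=0$ on $H$, that is, if $H$ is integrable. The side $\{r<0\}$ is \emph{strictly Levi convex} if $L_r>0$ on $H$. This means that $H$ is a positive contact structure for the boundary orientation, so the condition depends on $J$ only through $H$ and the orientation of $X$. When it holds, $e^{Cr}$ is strictly plurisubharmonic near a given point of $M$ for large $C$.

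\begin{lemma}\label{patch}
Let $J_0$ be an almost complex structure on a compact manifold, and let $J$ be a structure on an open subset which is $C^0$-close to $J_0$.
\begin{itemize}
\item[(i)] The restriction of $J$ to a compact subset extends to a global structure, $C^0$-close to $J_0$, which equals $J_0$ outside the open subset and wherever $J=J_0$.
\item[(ii)] If a plane field $H$ is $C^0$-close to a field of complex lines, then it is invariant under a structure which is $C^0$-close to $J$ and equals $J$ wherever $JH=H$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Structures near $J_0$ correspond bijectively to small $J_0$-antilinear endomorphisms $(J_0+J)^{-1}(J_0-J)$. Multiply this endomorphism by a cut-off function.

(ii) Let $H'$ be the $J$-complex line nearest to $H$, and let $\pi,\pi'$ be the orthogonal projections onto $H,H'$. The map $A=\pi\pi'+(1-\pi)(1-\pi')$ is close to the identity and sends $H'$ to $H$. Take $AJA^{-1}$.
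\end{proof}

\begin{definition}
Let $M=\{r=0\}$ be Levi-flat. We call $r$ \emph{admissible} at a point if for some $c>0$ the inequality
\begin{equation}\label{adm}
L_{-\log|r|}(v)\ge c\left(|v|^2+r^{-2}|\partial r|^2(v)\right)
\end{equation}
holds off $M$ in a neighborhood of this point.
\end{definition}

Suppose that a relatively compact domain $\Omega$ has a defining function $r$ which is admissible on $\overline\Omega$. Then $-\log|r|$ is a strictly plurisubharmonic exhaustion function. By \eqref{chain}, $-|r|^\eta$ is also strictly plurisubharmonic on $\Omega$ for all small $\eta>0$.

\begin{lemma}\label{stable}
At a point of $M$ it suffices to verify \eqref{adm} on one side of $M$. Admissibility on a compact set is preserved under $C^2$-small changes of $J$ and $C^3$-small changes of $r$, provided that the zero set of $r$ remains Levi-flat.
\end{lemma}
\begin{proof}
Only points of $M$ need discussion. Choose a local complex frame $e_1,e_2$ with $dr(e_1)=dr(Je_1)=0$. By \eqref{chain}, the matrix of $L_{-\log|r|}$ in the frame $e_1,re_2$ has the entries
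$$-L_r(e_1)/r,\qquad -L_r(e_1,e_2),\qquad |\partial r|^2(e_2)-rL_r(e_2).$$
Since $L_r(e_1)$ vanishes on $M$, they extend continuously across $M$, and they depend continuously on $(J,r)$ in the stated topology. Admissibility means that this matrix is positive definite.
\end{proof}

A nonempty compact set $K$ is a \emph{maximum set} if no strictly plurisubharmonic function, defined near a point of $K$, has a local maximum on $K$ at this point (compare \cite{Sl}). The next lemma uses the duality method of D.~Sullivan \cite{Su} and R.~Harvey and H.B.~Lawson \cite{HL}.

\begin{lemma}\label{dual}
Let $\Omega$ be a relatively compact domain with a defining function $r$ which is admissible along $b\Omega$. If $\Omega$ contains no maximum set, then it has a defining function which is admissible on $\overline\Omega$.
\end{lemma}
\begin{proof}
Let $Q\subset\Omega$ be compact. We claim that some $u\in C_0^\infty(\Omega)$ is strictly plurisubharmonic at all points of $Q$. Otherwise the Hahn--Banach theorem gives a probability measure on the unit tangent vectors over $Q$ which annihilates every $L_u$. Let $K\subset Q$ be the projection of its support.

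Since $K$ is not a maximum set, there are $p\in K$ and a strictly plurisubharmonic $u$ near $p$ with $u\le u(p)=0$ on $K$. After subtracting a small positive quadratic function we may assume that the maximum is strict. Let $\chi$ be convex and nondecreasing, with $\chi'(0)>0$ and $\chi=0$ on $(-\infty,-\delta]$. For small $\delta$, the product of $\chi(u)$ with a cut-off function has a Levi form which is nonnegative over $K$ and positive at $p$. This contradiction proves the claim.

The function $\phi=-\log|r|$ is strictly plurisubharmonic on $\{\phi\ge a\}$ for some $a$. Take $u$ as in the claim for $Q=\{\phi\le a+1\}$. Let $\chi$ now be convex, constant on $(-\infty,a]$, and equal to the identity on $[a+1,\infty)$. For small $\delta>0$ the function $\tilde\phi=\chi(\phi)+\delta u$ is strictly plurisubharmonic on $\Omega$ and equals $\phi$ near $b\Omega$. The defining function $-e^{-\tilde\phi}$ is admissible on $\overline\Omega$.
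\end{proof}

\section{Levi-flat circle bundles}

Let $E$ be a complex line bundle over a Riemann surface with local coordinate $s=s_1+is_2$. Let $P$ be the circle bundle of real rays in $E$, with local angular coordinate $\theta$. A \emph{tube} is a hypersurface in $E$ which meets every open ray once and transversally. We identify it with $P$.

A plane field on a tube which is transverse to $\partial_\theta$ is the kernel of a unique form $\alpha$ on $P$ with $\alpha(\partial_\theta)=1$. If the planes are the complex tangent planes, we call $\alpha$ the \emph{tangency form} of the tube. We call $\alpha$ \emph{concave} if $\alpha\wedge d\alpha$ is a negative multiple of $d\theta\wedge ds_1\wedge ds_2$. For a tangency form this means that the exterior of the tube is strictly Levi convex. A rotation invariant form $d\theta-b$ is concave exactly when $db>0$. For example, the tube $\log|\xi|^2=\sigma(s)$ in $\C^2$ has the tangency form $d\theta-\frac12d^c\sigma$.

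The following model is a variant of the flat disc bundles of K.~Diederich and T.~Ohsawa \cite{DO}.

\begin{proposition}\label{model}
Let $S$ be a compact Riemann surface of genus $g$ with marked points $p_1,\dots,p_l$. Let $\kappa_j\ge0$ be a strictly subharmonic germ at $p_j$, and let $e$ be an integer with $0<e\le2g-2-3l$. Then there exist a Hermitian line bundle $E\to S$ of degree $e$, a complex structure $J_E$ on $E$, a constant $\gamma>0$, and a function $\kappa:S\to[0,\frac1{10}]$ equal to $\gamma\kappa_j$ near $p_j$, with the following properties. Here $\xi$ denotes a unitary fiber coordinate.
\begin{itemize}
\item[(i)] The projection is holomorphic and $J_E$ is standard on the fibers. Near each $p_j$ one can choose $\xi$ to be holomorphic.
\item[(ii)] The tube $|\xi|=1$ is real analytic and Levi-flat.
\item[(iii)] The function $r_E^-=e^{-\kappa}(|\xi|^2-1)$ is admissible on $\{|\xi|\le1\}$, and $r_E^+=e^{-\kappa}\log|\xi|^2$ is admissible on $\{1\le|\xi|\le3\}$.
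\item[(iv)] For $\mu$ near $1$, the segment joining the tangency form of $\{r_E^+=\mu\}$ to its average under rotations consists of concave forms.
\end{itemize}
\end{proposition}
\begin{proof}
Choose a divisor $D\ge3\sum p_j$ of degree $2g-2-e$. As $\deg D<2g-2$, there is a conformal metric of constant negative curvature on $S$ with cone angle $2\pi(1+D(p))$ at every point $p$ (see \cite{Tr}). Its developing map $a:\widetilde S\to\D$ is holomorphic and equivariant under a representation $\pi_1(S)\to\operatorname{Aut}\D$. The divisor of $da$ is the lift of $D$. Put
$$E=\{(s,\zeta)\in\widetilde S\times\CP^1:\zeta\ne a(s)\}/\pi_1(S),\qquad \xi=\frac{1-\overline{a}\zeta}{\zeta-a}.$$
An automorphism $A$ of $\D$, applied to both $a$ and $\zeta$, multiplies $\xi$ by $|A'(a)|/A'(a)$. Hence $\xi$ identifies the complex surface $E$ with the Hermitian line bundle induced by $a^*T^*\D$, which has degree $2g-2-\deg D=e$. The tube $|\xi|=1$ is $|\zeta|=1$, and this gives (ii).

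Write $\Pi_\zeta=4|d\zeta|^2/(1-|\zeta|^2)^2$. This form is invariant under $\zeta\mapsto1/\zeta$. The identity
$$|\xi|^2-1=(1-|\zeta|^2)(1-|a|^2)|\zeta-a|^{-2}$$
shows that $\phi=-\log\bigl||\xi|^2-1\bigr|$ has the Levi form $\Pi_\zeta+\Pi_a$. For $1<|\xi|\le3$ put $u=\log|\xi|^2$. Then $-\log u$ is a function of $\phi$ with derivative $(1-e^{-u})/u$. This derivative exceeds $\frac13$ and increases with $\phi$, so $L_{-\log u}\ge\frac13(\Pi_\zeta+\Pi_a)$.

Let $\kappa_0\ge0$ be a function on $S$ which extends the $\kappa_j$ and is strictly subharmonic near the support of $D$. For $\kappa=\gamma\kappa_0$ with small $\gamma$ we have $\frac13\Pi_a+L_\kappa>0$ on $S$. This proves (iii).

In the holomorphic fiber coordinate $W=1/(\zeta-a)$ the tube $\{r_E^+=\mu\}$ has an equation $|W-c(s)|=R(s)$, and $\theta=\arg(W-c)$. Restricting $d^c(\log|W-c|-\log R)$ to the tube, we find that its tangency form is $\alpha_1$, where
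$$\alpha_\nu=d\theta-d^c\log R+\nu\operatorname{Im}\bigl(2R^{-1}e^{-i\theta}\,\overline\partial c\bigr).$$
The average of $\alpha_1$ is $\alpha_0$. Moreover
$$-\alpha_\nu\wedge d\alpha_\nu=\bigl(\Delta\log R+\nu A_1-4\nu^2R^{-2}|c_{\overline s}|^2\bigr)\,d\theta\wedge ds_1\wedge ds_2,$$
where $A_1$ has mean zero in $\theta$. By (iii) the expression in parentheses is positive for $\nu=1$. Averaging in $\theta$ shows that it is positive for $\nu=0$. It is a concave function of $\nu$, so (iv) follows.

It remains to make $\xi$ holomorphic near $p_j$. Normalize a local branch of $a$ by $a(p_j)=0$. Then $a=O(s^4)$ in a coordinate centered at $p_j$. Replace $a$ by $\chi(s/\delta)a$, where $\chi$ vanishes near $0$ and equals $1$ outside $\D$. Keep the formula for $\xi$, and keep $(s,\zeta)$ as holomorphic coordinates. Now $\xi=1/\zeta$ near $p_j$, and (ii) still holds. As $\delta\to0$ the new map tends to $a$ in $C^3$, so the new complex structure tends to the old one in $C^2$ on compact subsets of $E$. For small $\delta$, property (iii) is preserved by Lemma \ref{stable}, and (iv) is preserved because concavity is an open condition.
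\end{proof}

\section{Construction of Levi-flat hypersurfaces}\label{constr}

Let $(X,J_0)$ be a closed connected almost complex four-manifold. Let $\Gamma\subset X$ be a compact irreducible complex curve near which $J_0$ is integrable. We denote its normalization by $S$ and the genus of $S$ by $g$.

\begin{definition}
The curve $\Gamma$ is \emph{adapted} if it has $N\ge0$ singular points, each given in suitable holomorphic coordinates by $x(y^2-x^{2k})=0$ with the same $k\ge2$, and if the integer $e=\Gamma^2-(3k-1)N$ satisfies
\begin{equation}\label{MW}
kN<e\le2g-2-9N .
\end{equation}
\end{definition}

Our first main result is the following

\begin{theorem}\label{flat}
Let $\Gamma$ be adapted, let $U$ be a neighborhood of $\Gamma$, and let $\varepsilon>0$. Then there exist an almost complex structure $J$ on $X$, with $J=J_0$ outside $U$ and $\|J-J_0\|_{C^0}<\varepsilon$, and a domain $\Omega_-$, relatively compact in $U$, with smooth connected boundary $M$, such that $J$ is integrable near $M$ and $M$ is real analytic and Levi-flat for $J$.
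\end{theorem}

The construction depends on a parameter $t>0$ tending to $0$. We first fix the notation.

Over each singular point, $S$ has three marked points. Those of type $\pm$ correspond to the branches $y=\pm x^k$, and that of type $0$ corresponds to $x=0$. To each marked point we attach coordinates $(s,w')$ and constants $n,m,c$:
$$
\begin{array}{c|ccccc}
\text{type}&s&w'&n&m&c\\ \hline
\pm&x&y\mp x^k&k-2&1&t^4/2\\
0&y&x&-k-1&2&t^{3k+2}
\end{array}
$$
The pairwise intersection numbers of the branches are $k,1,1$. Hence the normal bundle $\NN$ of the immersion $S\to X$ has degree $\Gamma^2-2(k+2)N$. Summing over all marked points, we get
\begin{equation}\label{degree}
\deg\NN-\sum n=\deg\NN-(k-5)N=e .
\end{equation}
Apply Proposition \ref{model}, taking for $\kappa_j$ the restrictions of $|x|^2+|y|^2$ to the branches. Near the singular points we also write $\kappa=\gamma(|x|^2+|y|^2)$.

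Fix a small $\varrho<\frac18$ such that the descriptions of $\kappa$ and $J_E$ near the marked points hold in a neighborhood of $|s|\le2\varrho$. Let $S_0$ be $S$ minus the discs $|s|<\varrho$. We call the annuli $\varrho\le|s|\le2\varrho$ the \emph{collars}. At each singular point put
$$B=\{|x|,|y|\le2\varrho\},\qquad B'=\{|x|,|y|\le\varrho\},$$
and assume that $\kappa\le\frac1{10}$ on $B$. Whatever is done in $B$ is done at every singular point.

Choose a smooth tubular neighborhood of $S_0$, modelled on $\NN$, whose differential along $S_0$ is complex linear and which is given by $(s,w')$ over the collars. Translate it along the fibers by $t^3$ times a fixed smooth section equal to $1/s$ on the collars. The new fiber coordinate over the collars is
$$w=w'-t^3/s .$$
By \eqref{degree} there is a smooth complex linear isomorphism $\iota:E|_{S_0}\to\NN|_{S_0}$ given by $\xi\mapsto s^n\xi$ over the collars. Using a fixed partition of unity, choose a positive function $c_t$ on $S_0$ which equals $c$ on each collar and is $O(t^4)$ with all derivatives. The formula $w=c_t\,\iota(\xi)$ identifies the part $|\xi|\le3$ of $E|_{S_0}$ with a subset of $X$. Over the collars $\xi=w/(cs^n)$, so $J_E=J_0$ there.

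In $B$ we consider the functions
$$f_\pm=xy-t^3\mp x^{k+1},\qquad z=\frac{xy-t^3}{t^2x^k},\qquad Z=\frac{f_+f_-}{t^4x^{2k}}=z^2-\frac{x^2}{t^4}.$$
Note that $Z=\infty$ on $\{x=0\}$, and that $(x,z)$ are holomorphic coordinates on $\{x\ne0\}$. Thus $dZ\ne0$ on $\{|Z|=1\}$, and this set is a real analytic Levi-flat hypersurface. We also put
$$\psi=10+\kappa+\log\bigl(t^8|f_+|^{-2}+t^8|f_-|^{-2}\bigr),\qquad V=\{\psi>-3\}\subset B .$$

\begin{lemma}\label{ends}
We have $\psi\ge10-\log|Z|^2$. For small $t$ we have $|x|\ge t^3$ on $V$, and $V\setminus B'$ lies over the collars, with $w=O(t^4)$. Over the collars,
\begin{align}
Z&=\pm\xi\Bigl(1\pm\frac{w}{2s^k}\Bigr)&&\text{for type }\pm,\label{endpm}\\
z&=\xi\Bigl(1+\frac{sw}{t^3}\Bigr)^{-k},\qquad x=\frac{t^3}{s}+w&&\text{for type }0.\label{endzero}
\end{align}
\end{lemma}
\begin{proof}
The first inequality follows from $|f_+|^2+|f_-|^2\ge2|x|^{2k+2}\ge|x|^{4k}$. On $V$ one of the functions $f_\pm$ is $O(t^4)$. So $x(y\mp x^k)=t^3+O(t^4)$ for one choice of the sign, while $|y\mp x^k|\le\frac12$. This gives the second assertion. On a collar of type $\pm$ we have $f_\pm=sw$ and $f_\mp=s(w\pm2s^k)$. On a collar of type $0$ we have $xy-t^3=sw$. The formulas follow.
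\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Over a collar, on the set $\frac14\le|\xi|\le3$, define $\xi_1=\pm Z$ for type $\pm$. For type $0$ let $\xi_1$ be the square root of $Z$ which is close to $\xi$. By Lemma \ref{ends}, $\xi_1$ is holomorphic and $\xi_1-\xi\to0$ with all derivatives in $(s,\xi)$. The same lemma shows that the part of $\{|Z|=1\}$ in $B\setminus B'$ consists exactly of the three tubes $|\xi_1|=1$.

Let $\chi_1(s)$ equal $1$ for $|s|\le\frac32\varrho$ and $0$ near $|s|=2\varrho$. Let $\chi_2(\xi)$ equal $0$ for $|\xi|\le\frac13$ and $1$ for $|\xi|\ge\frac12$. Put $\hat\xi=\xi+\chi_1(\xi_1-\xi)$, and define
$$
M=\begin{cases}
\{|Z|=1\}&\text{in }B',\\
\{|\hat\xi|=1\}&\text{over the collars},\\
\{|\xi|=1\}&\text{over the rest of }S_0 .
\end{cases}
$$
These pieces fit together to a closed embedded hypersurface. It bounds the open set $\Omega_-$ formed by $\{|Z|<1\}\cap B'$ and the interior of the tube over $S_0$. By the maximum principle every leaf in $B'$ reaches $bB'$. Since $S_0$ is connected, $M$ is connected, and hence so is $\Omega_-$.

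In $B'$ put $J=J_0$. Over the collars, on $|\xi|\le3$, let $J$ be the structure whose $(1,0)$-forms are spanned by
$$ds\qquad\text{and}\qquad d\xi+\chi_2\,d(\hat\xi-\xi).$$
Over the rest of $S_0$, on $|\xi|\le3$, put $J=J_E$. For $|s|\le\frac32\varrho$ and near $|s|=2\varrho$ the function $\hat\xi$ is $J_0$-holomorphic, so these definitions agree. Over the collars $(s,\hat\xi)$ are $J$-holomorphic coordinates near $M$. Hence $J$ is integrable near $M$, and $M$ is real analytic and Levi-flat.

We now compare $J$ with $J_0$ over $S_0$. The projection to $S_0$ is $J$-holomorphic, and on the fibers $J$ tends to the standard structure. In the coordinates $(s,\xi)$ there is a field of $J$-complex lines of bounded slope. In the coordinates $(s,w)$ its slope is $O(t^4)$. Hence $J$ is uniformly close to the direct sum structure on $TS_0\oplus\NN$, and the same holds for $J_0$. So $\|J-J_0\|_{C^0}\to0$. Finally, Lemma \ref{patch}(i) allows us to modify $J$ on $\frac52\le|\xi|\le3$ so that it extends by $J_0$ to $X$. For small $t$ the whole construction takes place in $U$.
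\end{proof}

\section{Bounded strictly plurisubharmonic exhaustion functions}

We keep the notation of Section \ref{constr} and put $\Omega_+=X\setminus\overline\Omega_-$. The theorem of \cite{DS} does not apply to $\Omega_\pm$, because there is no strictly plurisubharmonic function near $M$. Nevertheless its conclusion can be achieved.

\begin{theorem}\label{stein}
Assume in addition that $X\setminus\Gamma$ carries a strictly $J_0$-plurisubharmonic function. Then $J$ and $M$ in Theorem \ref{flat} can be chosen so that each of the domains $\Omega_\pm$ has a defining function $r$ which is admissible on its closure. In particular, both domains are Stein, and $-|r|^\eta$ is a bounded strictly plurisubharmonic exhaustion function for small $\eta>0$.
\end{theorem}

We first treat $\Omega_-$ and a neighborhood of $M$. Then we sweep out the part of $\Omega_+$ where $J\ne J_0$ by strictly Levi convex hypersurfaces. On $V$ we use the pluriharmonic function
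$$\tau=\log|x|/\log t^3\in[0,1].$$
Over the collars it tends to $m-1$ with all derivatives.

\begin{lemma}\label{defining}
For small $t$ the domain $\Omega_-$ has a defining function $r^-$ which is admissible on $\overline\Omega_-$. There is also a defining function $r^+$ of $M$, positive on the side of $\Omega_+$, which is admissible on a compact neighborhood $\{0\le r^+\le\frac32\}$ of $M$ in $\overline\Omega_+$. In $B'$, and over the \emph{inner collars} $\varrho\le|s|\le\frac54\varrho$, it equals
$$r_B^+=2^{-\tau}e^{-\kappa}\log|Z|^2 .$$
Over $S_0$ it tends to $r_E^+$ with all derivatives in $(s,\xi)$.
\end{lemma}
\begin{proof}
Let $0\le\chi\le1$ vanish on $[0,\frac34]$ and equal $1$ on $[\frac78,1]$. Put $u=\chi(\tau)\log(1+|z|^2)$ and
$$r_B^-=(|Z|^2-1)\exp\bigl(-\kappa-u-C\tau(\tau-1)\bigr).$$
On $\{|Z|\le1,\ \tau\ge\frac34\}$ we have $|x^2/t^4|\le t^{1/2}$. Therefore $|z|^2\le2$ there, and differentiating $z^2=Z+x^2/t^4$ gives $|z\,dz|\le|dZ|+|\partial\tau|$ for small $t$. Since $\log(1+|z|^2)$ is plurisubharmonic,
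$$L_u\ge-C_1\bigl(|z\,dz|\,|\partial\tau|+|\partial\tau|^2\bigr)\ge-|dZ|^2-C_2|\partial\tau|^2,$$
with constants independent of $t$. Take $C=C_2$. As $L_{\tau(\tau-1)}=2|\partial\tau|^2$, we obtain, for the structure $J_0$,
$$L_{-\log|r_B^-|}\ge\frac{3|dZ|^2}{(1-|Z|^2)^2}+L_\kappa\quad\text{on }\{|Z|<1\}.$$
On $V\cap\{|Z|>1\}$ a direct computation gives
$$L_{-\log r_B^+}=\frac{4|dZ|^2}{(|Z|\log|Z|^2)^2}+L_\kappa .$$
So $r_B^\pm$ are admissible on the respective sides of $\{|Z|=1\}$.

Over the collars, Lemma \ref{ends} shows that $r_B^\pm\to r_E^\pm$ with all derivatives in $(s,\xi)$. For type $0$ this uses $|\xi|^4-1=(|\xi|^2-1)(1+|\xi|^2)$ and $2^{-\tau}\to\frac12$. The functions $r_E^\pm\bigl(s,\xi+\chi_2(\hat\xi-\xi)\bigr)$ have the same limits and vanish on $M$. Join $r_B^\pm$ to them by a fixed cut-off function of $s$ on $\frac54\varrho\le|s|\le\frac32\varrho$, where both vanish on $M$. Continue by $r_E^\pm$ over the rest of $S_0$. In the coordinates $(s,\xi)$ we also have $J\to J_E$ with all derivatives on $|\xi|\le\frac52$. Hence Lemma \ref{stable} gives admissibility over the collars. Note finally that $r_E^+\le\frac32$ implies $|\xi|<\frac52$.
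\end{proof}

Put $T=3\log(1/t)$. From now on $\chi$ denotes a fixed nondecreasing function equal to $0$ on $[0,\frac32]$ and to $1$ on $[2,\infty)$. On each collar put, for $\mu\ge1$,
\begin{equation}\label{sigma}
\sigma_\mu=(1-q)\mu e^\kappa+q\bigl(\kappa-(n+1)\log|s|^2\bigr),\qquad q=\frac{\chi(\mu)}{\chi(\mu)+m(1-\chi(\mu))}.
\end{equation}
These functions are strictly subharmonic. They do not depend on $t$, and for $\mu\ge2$ they do not depend on $\mu$.

\begin{lemma}\label{levels}
On $B\cap\{|Z|>1\}$ there is a smooth function $\lambda>0$ with the following properties.
\begin{itemize}
\item[(i)] $\lambda=r_B^+$ where $\lambda\le\frac32$, and $\lambda=-\psi$ where $\lambda\ge2$.
\item[(ii)] Near every point $p$ there is a strictly $J_0$-plurisubharmonic function whose maximum on $\{\lambda\ge\lambda(p)\}$ is attained at $p$.
\item[(iii)] Over each collar, for $1\le\mu\le T+1$, the set $\{\lambda=\mu\}$ is a tube
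$$\log|\xi|^2=\sigma_\mu(s)+\mathrm{const}+o(1).$$
The constant depends on $t$ and $\mu$. The error tends to $0$ with all derivatives in $(s,\theta)$, uniformly in $\mu$. The derivative of $\lambda$ along the rays is positive. For $\mu\ge2$ the tube is $|sw|^2e^{-\kappa}/m=t^8e^{\mu+10}(1+o(1))$.
\end{itemize}
\end{lemma}
\begin{proof}
On $V\cap\{|Z|>1\}$ put
$$G^0_\mu=\mu\,2^\tau e^\kappa-\log|Z|^2,\qquad G^1_\mu=\mu+\psi,$$
and let $G_\mu=(1-\chi(\mu))G^0_\mu+\chi(\mu)G^1_\mu$. For $\mu>0$ these functions are strictly plurisubharmonic. By Lemma \ref{ends},
$$G^1_\mu-G^0_\mu\ge10+\mu-2\mu e^{1/10}>0\qquad\text{for }0\le\mu\le2.$$
Hence $\partial_\mu G_\mu>0$. Since $G_0<0<G_3$, the equation $G_\lambda=0$ defines a smooth function $\lambda$. Outside $V$ put $\lambda=-\psi$. This gives (i). In (ii) take $G_{\lambda(p)}$, or $\psi$ if $\lambda(p)>2$.

We prove (iii). On the part $|\xi|\ge\frac12$ of $V$ over a collar, \eqref{endpm} and \eqref{endzero} give
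$$G^0_\mu=m\bigl(\mu e^{\kappa(s)}-\log|\xi|^2\bigr)+o(1)\qquad(\mu\le2).$$
On the larger set $|\xi|\ge\frac12$, $|w|\le t^2$ we have
$$\psi=10+\log t^8-\log\bigl(|sw|^2e^{-\kappa(s)}/m\bigr)+o(1).$$
For type $\pm$ this is clear. For type $0$ it follows from $f_\pm=sw\mp x^{k+1}$ and $x^{k+1}/w=O(t)$. Both errors tend to $0$ with all derivatives in $(s,\log\xi)$. Thus $G_\mu$ is, up to $o(1)$, a decreasing affine function of $\log|\xi|^2$. Solving $G_\mu=0$ and using $|sw|=c|s|^{n+1}|\xi|$, we obtain (iii).
\end{proof}

The isomorphism $\iota$ identifies the bundles of rays of $E$ and $\NN$ over $S_0$. This identification does not depend on $t$, and we denote both bundles by $P$. Over the collars we use $\theta=\arg\xi$.

\begin{lemma}\label{forms}
If $\varrho$ is small enough, there exist a Hermitian metric $h$ on $\NN|_{S_0}$, equal to $|sw|^2e^{-\kappa}/m$ over the collars, and a smooth family $\alpha_\mu^0$, $\mu\ge1$, of concave forms on $P$, both independent of $t$, such that:
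\begin{itemize}
\item[(i)] for $\mu$ near $1$, $\alpha^0_\mu$ is the $J_E$-tangency form of $\{r_E^+=\mu\}$;
\item[(ii)] over the collars, $\alpha^0_\mu=d\theta-\frac12d^c\sigma_\mu$;
\item[(iii)] for $\mu\ge2$, $\alpha^0_\mu$ is the tangency form of $\{|w|_h=1\}$ in the holomorphic line bundle $\NN$.
\end{itemize}
\end{lemma}
\begin{proof}
Twisted by the sum of the marked points, $\NN$ has degree $e+(k-2)N>0$. Choose a metric of positive curvature on the twisted bundle. Near a marked point it has the form $|sw|^2e^{-\varphi}$, with $\varphi$ strictly subharmonic. Add to $\varphi$ a small multiple of a cut-off of $\log|s|$. Then, near the marked point, take the regularized maximum of the result and $\kappa+\log m-C$, with the same large $C$ at all marked points. After multiplication by $e^{-C}$ we obtain a positively curved metric $h$ of the required form near the marked points. This construction does not involve $\varrho$.

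By Stokes' theorem, concave invariant forms $d\theta-b$ on the collars extend to a concave invariant form over the connected surface $S_0$ as soon as
$$\frac1{2\pi}\sum\int_{|s|=2\varrho}b<e .$$
Indeed, $db$ then extends to a positive $2$-form with the correct integral. For $b=\frac12d^c\sigma_\mu$ the left side is at most $kN+O(\varrho^2)$, because $-(n+1)$ equals $k$ for type $0$ and is negative for type $\pm$. By \eqref{MW} the extension exists for all $\mu$ when $\varrho$ is small.

The extensions form a convex set, so they can be chosen smoothly in $\mu$. We may take the form in (iii) for $\mu\ge2$, and the average of the form in (i) for $\mu$ near $1$. Finally, for $\mu$ still closer to $1$, pass from this average to the form itself along the segment of Proposition \ref{model}(iv). This changes nothing over the collars, where the form is already invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stein}]
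We describe a tube over $S_0$ by its radius in the metric $h$, which is a function on $P$. Consider three increasing families of radii:
\begin{itemize}
\item $R^1_\mu$, the radius of $\{r^+=\mu\}$, for $\mu\le\frac32$;
\item $R^2_\mu$, the radius of $\{\lambda=\mu\}$, over the inner collars;
\item $R^3_\mu=t^4e^{(\mu+10)/2}$.
\end{itemize}
The first two agree where both are defined. Take a partition of unity $\eta_1,\eta_2,\eta_3$ on $S_0\times[1,\infty)$, independent of $t$ and subordinate to their domains. We require that $\eta_1=1$ near $\mu=1$, that $\eta_3=0$ near $bS_0$, and that the $\eta_i$ do not depend on $\mu$ for $\mu\ge2$. For $1\le\mu\le T+1$ put
$$R_\mu=R^1_1+\int_1^\mu\sum_i\eta_i\,\partial_\nu R^i_\nu\,d\nu=\sum_i\eta_iR^i_\mu-\int_1^\mu\sum_iR^i_\nu\,\partial_\nu\eta_i\,d\nu .$$
Then $\partial_\mu R_\mu>0$. We have $R_\mu=R^1_\mu$ for $\mu$ near $1$, and $R_\mu=R^2_\mu$ near $bS_0$. The last integral is $O(t^4)$ with all derivatives on $P$. By Lemma \ref{levels}(iii), $R_\mu\to0$ in $C^1(P)$ uniformly in $\mu$. For $\mu\ge T-1$ we have $R_\mu=R^3_\mu(1+o(1))$ with all derivatives, and this radius has the order of $t^{5/2}$.

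The $J$-tangency form $\alpha_\mu^J$ of the tube $R_\mu$ is $\alpha^0_\mu+o(1)$ in $C^1$ on each of the following three sets.
\begin{itemize}
\item For $\mu$ near $1$ this follows from Lemma \ref{defining}, since $J\to J_E$ in the coordinates $(s,\xi)$.
\item Near $bS_0$ it follows from Lemma \ref{levels}(iii), since $J=J_0$ there.
\item For $\mu\ge T-1$ we again have $J=J_0$. After dilating the fibers by $t^{-5/2}$, the structure $J_0$ tends with all derivatives to the complex structure of $\NN$, and the translation of order $t^3$ tends to $0$.
\end{itemize}
Choose a cut-off function $\eta(s,\mu)$ supported in the union of these sets, with derivatives bounded independently of $t$. Let it equal $1$ near $\mu=1$, near $bS_0$, and for $\mu\ge T$. The family $\alpha^0_\mu$ is compact. Therefore, for small $t$, all the forms
$$\alpha_\mu=\eta\,\alpha^J_\mu+(1-\eta)\,\alpha^0_\mu$$
are concave.

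Their kernels define a plane field $H$ on the union of the tubes. The forms $\alpha_\mu$ are bounded and $R_\mu\to0$ in $C^1$, so the slope of $H$ in the coordinates $(s,w)$ tends to $0$. By Lemma \ref{patch}(ii), a $C^0$-small change of $J$ makes $H$ a field of complex lines. This change is supported in the tubes with $1<\mu\le T$, away from $B'$. So the conclusions of Theorem \ref{flat} remain valid, $r^-$ remains admissible on $\overline\Omega_-$, and $r^+$ remains admissible on $\{0\le r^+\le1\}$. Now the exterior of every tube $R_\mu$ is strictly Levi convex.

Define a continuous function $\Lambda:\Omega_+\to(0,T+1]$ as follows. It equals $r^+$ on $\{r^+\le1\}$, it equals $\min(\lambda,T+1)$ in $B'$, it equals $\mu$ on the tube $R_\mu$, and it equals $T+1$ elsewhere. We have $J=J_0$ on $\{\Lambda>T\}$. This set does not meet $\Gamma$. Indeed, over $S_0$ the curve $\Gamma$ satisfies $w=O(t^3)$. On $\Gamma\cap B$ one of the functions $f_\pm$ equals $-t^3$, so that $-\psi\le2\log(1/t)$.

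Suppose that $K\subset\Omega_+$ is a maximum set, and let $p\in K$ minimize $\Lambda$ on $K$. In each of the following cases we find a strictly plurisubharmonic function with a local maximum on $K$.
\begin{itemize}
\item If $\Lambda(p)\le1$, take $-\log r^+$.
\item If $1<\Lambda(p)<T+1$ and $p\in B'$, use Lemma \ref{levels}(ii).
\item If $1<\Lambda(p)<T+1$ and $p\notin B'$, take $e^{-C\Lambda}$ with large $C$.
\item If $\Lambda(p)=T+1$, then $K\subset X\setminus\Gamma$ and $J=J_0$ near $K$. Take the function given by the hypothesis of the theorem.
\end{itemize}
Hence $\Omega_+$ contains no maximum set, and Lemma \ref{dual} completes the proof.
\end{proof}

\section{Levi-flat hypersurfaces in the projective plane}

We denote by $J_{st}$ and $\omega_{FS}$ the standard structure and the Fubini--Study form of $\CP^2$.

\begin{theorem}\label{plane}
Let $U$ be a neighborhood of a line in $\CP^2$ and let $\varepsilon>0$. There exist a smooth closed connected hypersurface $M\subset U$ and smooth almost complex structures $J$ and $J'$ on $\CP^2$, equal to $J_{st}$ outside $U$ and $\varepsilon$-close to $J_{st}$ in the $C^0$ norm, such that:
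\begin{itemize}
\item[(i)] $M$ is Levi-flat for both structures, with the same Levi foliation;
\item[(ii)] $J'$ is compatible with $\omega_{FS}$;
\item[(iii)] $J$ is integrable near $M$, and $M$ is real analytic for $J$;
\item[(iv)] both components of $\CP^2\setminus M$ are Stein for $J$, and each has a strictly plurisubharmonic exhaustion function $-|r|^\eta$, where $r$ is a smooth defining function and $\eta>0$.
\end{itemize}
\end{theorem}

It remains to find an adapted plane curve.

\begin{lemma}\label{curve}
The curve $\Gamma_0\subset\CP^2$ of degree $19$ given by
$$u_1\,(u_2u_0^8-u_1^9)^2=u_2^{19}$$
is adapted, with $N=1$, $k=85$, $g=66$ and $e=107$.
\end{lemma}
\begin{proof}
The line $u_2=0$ meets $\Gamma_0$ only at $O=[1:0:0]$. In the chart $u_2=1$ put $v=u_0^8-u_1^9$. The equation becomes
$$v\ne0,\qquad u_1=v^{-2},\qquad u_0^8=v+v^{-18}.$$
The function $v+v^{-18}$ has $19$ simple zeros. Hence this affine curve is smooth and connected, and $\Gamma_0$ is irreducible.

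In the chart $u_0=1$ the curve is $u_1(u_2-u_1^9)^2=u_2^{19}$, of multiplicity three at $O$. The substitution $u_1=u_2^{17}a$ gives $a(1-u_2^{152}a^9)^2=1$, and hence a smooth branch tangent to $u_1=0$. The substitution $u_2=u_1^9(1+a)$ gives $a=\pm u_1^{76}(1+a)^{19/2}$, and hence two smooth branches $u_2=u_1^9\pm u_1^{85}+\cdots$.

Choose a coordinate $x$ which vanishes on the first branch. The other two branches are graphs $u_2=b_0(x)\pm x^{85}b_1(x)$ with $b_1(0)\ne0$. With $y=(u_2-b_0)/b_1$ the curve becomes $x(y^2-x^{170})=0$. Thus $k=85$, and
$$g=\tfrac{18\cdot17}{2}-(85+2)=66,\qquad e=19^2-(3\cdot85-1)=107 .$$
Condition \eqref{MW} reads $85<107\le121$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
The complement of a point in $\CP^2$ is the total space of $\mathcal O(1)$ over any line avoiding this point. Choose the point outside $\Gamma_0$ and outside the given line. A contraction of the fibers then moves $\Gamma_0$ into $U$. The complement of $\Gamma_0$ is affine, so it carries a strictly plurisubharmonic function. Theorems \ref{flat} and \ref{stein} give $M$ and $J$, with $J$ as close to $J_{st}$ as we wish.

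The tangent planes $H$ of the Levi foliation are close to $J_{st}$-complex lines, and in particular they are symplectic. Let $H^\omega$ be their symplectic orthogonal complement. Along $M$ consider the metric which agrees with the Fubini--Study metric on $H$ and on $H^\omega$ and makes these planes orthogonal. It is close to the Fubini--Study metric. Extend it to $\CP^2$ by a partition of unity, keeping it close to the Fubini--Study metric and equal to it outside $U$. The polar decomposition of $\omega_{FS}$ with respect to this metric gives a compatible structure $J'$ which is close to $J_{st}$ and preserves $H$.
\end{proof}

\begin{remark}
The Levi foliation of $M$ has no compact leaf, since such a leaf would be a symplectic surface in $\CP^2$ of self-intersection zero. By (iii) the foliation extends to a nonsingular $J$-holomorphic foliation of a neighborhood of $M$. This foliation has a compact minimal set which is not a curve.
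\end{remark}

\section{Stein decompositions of symplectic manifolds}

S.~Akbulut and R.~Matveyev \cite{AM} showed that every closed oriented four-manifold is a union of two Stein domains, one of which carries the opposite orientation. In the symplectic case we obtain two domains which are Stein for one global tame structure.

\begin{theorem}\label{sympl}
Let $(X,\omega)$ be a closed connected symplectic four-manifold with $[\omega]\in H^2(X;\mathbb Q)$. Then there exist an $\omega$-tame almost complex structure $J$ and a closed connected Levi-flat hypersurface $M$ which divides $X$ into two Stein domains. Each of them has a strictly plurisubharmonic exhaustion function $-|r|^\eta$, where $r$ is a smooth defining function. The structure $J$ is integrable near $M$.
\end{theorem}

\begin{proof}
We use the theorem of S.~Donaldson \cite{Do} in the form given by E.~Giroux \cite{Gi}. A large multiple of $[\omega]$ is dual to a connected symplectic surface $\Sigma$ whose complement is Weinstein. This means that $\omega=d\beta$ on $X\setminus\Sigma$, and that the Liouville field of $\beta$ is gradient-like for an exhausting Morse function $u$. Moreover, a neighborhood of $\Sigma$ is a disc bundle in a Hermitian line bundle $F\to\Sigma$ with a connection form $\alpha$ of positive curvature. There $\beta=(|w|^2-c)\alpha$ with a constant $c>0$, and $u$ is a function of $|w|$. By \cite[Chapter 12]{CE} we may assume that near each critical point $\beta=d^cu$ for a compatible complex structure.

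Fix a complex structure on $\Sigma$ inducing its orientation. Together with $\alpha$ it makes $F$ a holomorphic line bundle, whose complex structure is compatible with $\omega$ near $\Sigma$. Away from $\Sigma$ and the critical points, $\ker du\cap\ker\beta$ is a symplectic plane field, and it is a positive contact structure on the levels of $u$. It is preserved by the complex structures given near $\Sigma$ and near the critical points. Extend these to a compatible structure $J_0$ on $X$ which preserves this plane field. Choose $\delta>0$ small, so that $J_0$ is the structure of $F$ on $|w|\le3\delta$. By \eqref{chain}, for large $C$ the function $u_1=e^{Cu}$ is strictly plurisubharmonic on $X\setminus\{|w|<\delta\}$.

We next find an adapted curve $\Gamma\subset F$. Put $N_0=\deg F=\Sigma^2>0$. By the adjunction formula, $N_0=2g(\Sigma)-2+c_1(X)\cdot\Sigma$. If $c_1(X)\cdot[\omega]\le0$, then $\Gamma=\Sigma$ is adapted, with no singular points.

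Otherwise we may assume that $c_1(X)\cdot\Sigma\ge2$. Then $N_0\ge2g(\Sigma)$, so $F$ has two holomorphic sections without common zeros. Hence $F=p^*\mathcal O(1)$ for a map $p:\Sigma\to\CP^1$ of degree $N_0$. Regard $\Gamma_0$ as a curve in $\mathcal O(1)$, with normalization $S_1\to\CP^1$. After composing $p$ with an automorphism of $\CP^1$, its critical values differ from those of $S_1\to\CP^1$ and from the image of the singular point.

Let $\Gamma\subset F$ be the preimage of $\Gamma_0$. It has $N_0$ singular points, all with $k=85$. Its normalization is the smooth curve $S_1\times_{\CP^1}\Sigma$. This is an ample divisor in $S_1\times\Sigma$, so it is connected. We have $\Gamma^2=361N_0$ and $e=107N_0$, and the Riemann--Hurwitz formula gives $2g-2\ge130N_0$. So $\Gamma$ is adapted.

In both cases $\Gamma$ is the zero set of a polynomial $Q=w^d+a_1w^{d-1}+\dots+a_d$ with $a_i\in H^0(\Sigma,F^i)$. The function $u_2=-\frac1d\log|Q|^2+|w|^2$ is strictly plurisubharmonic on $\{|w|\le3\delta\}\setminus\Gamma$. Contract $\Gamma$ towards $\Sigma$ until $u_2$ is close to $-\log|w|^2+|w|^2$ on $\delta\le|w|\le3\delta$. After adding a constant, $u_2$ is positive on $|w|=\delta$ and negative on $|w|=3\delta$. For small $\delta'>0$, a regularized maximum of $u_2$ and $\delta'u_1$ on this shell joins them to a strictly plurisubharmonic function on $X\setminus\Gamma$. Now apply Theorems \ref{flat} and \ref{stein}. The resulting structure is tame because it is $C^0$-close to $J_0$.
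\end{proof}

The Levi foliation of $M$ is taut, since $\omega$ is positive on its leaves. The argument of the last section of \cite{DS} now gives contact approximations of it, in the sense of Y.~Eliashberg and W.~Thurston \cite{ET}, which are filled inside $X$.

\begin{corollary}
In Theorems \ref{plane} and \ref{sympl}, the Levi foliation is a $C^\infty$ limit of positive contact structures and also of negative ones. They are the complex tangent fields of the boundaries of strictly Levi convex Stein domains which exhaust the two sides of $M$.
\end{corollary}
\begin{proof}
On either side, the domain $\{|r|>\delta\}$ is Stein and strictly Levi convex for small $\delta$. Identify its boundary with $M$ by means of a collar. As $\delta\to0$, the contact forms induced by $d^cr$ converge with all derivatives to $d^cr|_M$. The two sides induce opposite orientations on $M$.
\end{proof}

\end{document}
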